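\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\atyp}{\operatorname{atyp}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\id}{\operatorname{id}}

\newtheorem{theorem}{Theorem}[subsection]
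\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{subsection}

\begin{document}

\title[Cohomology and complexity for distinguished orbits]{Cohomology and Complexity for the Tensor Categories of Distinguished Nilpotent Orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 18M15, 17B37; Secondary 17B08, 20G42}
\keywords{Finite tensor category, quantum group, tilting module, Slodowy slice, support variety, complexity}

\begin{abstract}
Coulembier, Etingof and Ostrik use quantum tilting modules to attach a finite braided tensor category to each distinguished nilpotent element $e$ of a simple Lie algebra. For roots of unity of odd order, under the usual restrictions, we prove that its cohomology ring is the ring of $Q$-invariant functions on the nilpotent part of the Slodowy slice at $e$. Here $Q$ is the reductive centralizer of $e$, a finite group. We also prove that the symmetric center is $\Rep Q$, and we find the support varieties and complexities of the images of tilting modules.

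The proof lengthens resolutions by translation functors and mapping cones, and does so in two cohomology theories at once. A Koszul complex with small support bounds the error at each stage.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $\cT$ be the category of tilting modules for the quantum group of a simple Lie algebra $\fg$ at a root of unity. Its semisimplification is a Verlinde category. By work of Ostrik \cite{Ost} and Bezrukavnikov \cite{Bez1}, the thick tensor ideals of $\cT$ are governed by nilpotent orbits, and the Verlinde category is the quotient belonging to the regular orbit. Coulembier, Etingof and Ostrik \cite{CEO}, using results of \cite{BEO,Str}, showed that every \emph{distinguished} nilpotent element $e$ gives a quotient of $\cT$ whose abelian envelope $\cC$ is a finite braided tensor category. It is not semisimple unless $e$ is regular.

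The construction says little about the homological algebra of $\cC$. As we recall it, Ostrik and Utiralova \cite{OU} studied the subregular orbit in type $G_2$ and conjectured descriptions of the cohomology ring and the symmetric center of $\cC$ in general. The credit for predicting \eqref{E:main} and \eqref{E:center} below is theirs, although no argument here depends on their work. We know of no earlier proof for a general orbit. For the analogous categories $\mathrm{Ver}_{p^n}$ in positive characteristic, Benson and Etingof \cite{BE} used a Koszul complex to obtain finite generation of cohomology and its Krull dimension. The goal of this paper is to compute the cohomology of $\cC$ for every $\fg$ and every distinguished $e$.

\subsection{Main Results}
Let $G$ be the adjoint group of $\fg$ and $\cN$ the nilpotent cone. The order of the root of unity is assumed to satisfy \eqref{E:ell}. Complete $e$ to an $\mathfrak{sl}_2$-triple $(e,h,f)$, let $Q\subseteq G$ be the centralizer of the triple, and put $S=(e+\fg^f)\cap\cN$. Give $\C[S]$ the Kazhdan grading. Theorem \ref{T:comparison} gives an isomorphism of graded algebras
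\begin{equation}\label{E:main}
\Ext^\bullet_{\cC}(\one,\one)\cong \C[S]^Q .
\end{equation}
More generally, let $F$ be the natural functor from the bounded derived category of the quantum group to $D^b(\cC)$, and let $u$ be the small quantum group. For all $X$ and $Y$ we prove
\begin{equation}\label{E:main2}
\Hom^\bullet_{D^b(\cC)}(FX,FY)\cong\Big(\Ext^\bullet_u(X,Y)\otimes_{\C[\cN]}\C[S]\Big)^Q,
\end{equation}
compatibly with composition and tensor products.

Theorem \ref{T:center} identifies the symmetric (M\"uger) center $\cC'$ of $\cC$:
\begin{equation}\label{E:center}
\cC'\simeq\Rep Q .
\end{equation}
De-equivariantizing by $Q$ therefore produces a nondegenerate braided finite tensor category whose cohomology ring is $\C[S]$ itself.

Finally, Theorem \ref{T:complexity} shows that a tilting module whose support is the closure of an orbit $O'\ge O=G\cdot e$ has image of complexity $\dim O'-\dim O$. In particular the unit object has complexity $\dim\cN-\dim O$.

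\subsection{Overview}
Our method has a parallel in the study of Kac modules for periplectic Lie superalgebras by Boe and Kujawa \cite{BK}, who in turn build on Brundan \cite{Bru}. Typical Kac modules are projective. An atypical one is resolved recursively: a translation of a less atypical module is an extension of the given module by a shifted one, and a mapping cone adds one term to the resolution. The growth of the resolution is then matched with a variety by passing to a single point, its centralizer, and a grading.

We take the atypicality of an object to be the dimension of its support inside $S$. After the preliminaries in Section \ref{S:prelim}, we show in Section \ref{S:res} that typical objects give complexes of projectives, and we resolve all other objects by translation functors and mapping cones. Where \cite{BK} has short exact sequences, we have a Koszul complex, which builds a typical object out of shifted copies of a given one. It shows that the recursion converges for the right side of \eqref{E:main2} as well as the left. In Section \ref{S:cohomology} we check that the two sides agree on typical objects and deduce \eqref{E:main}--\eqref{E:center}. Section \ref{S:support} treats support varieties.

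\subsection{Additional Questions}
The categories $\cC$ also exist at roots of unity excluded by \eqref{E:ell}, notably those of even order. We prove nothing in those cases, since we use theorems of \cite{ABG,Bez1,GK} that are stated for odd order. It would also be worthwhile to extend \eqref{E:main2} to orbits that are not distinguished. The results of Section \ref{SS:typical} already hold for them.

\section{Preliminaries}\label{S:prelim}

\subsection{Quantum Groups and Tilting Modules}
Let $G$ be a simple complex algebraic group of adjoint type, with Weyl group $W$, weight lattice $\Lambda$ and root lattice $\Lambda_r$. Let $q$ be a primitive $\ell$th root of unity, where
\begin{equation}\label{E:ell}
\text{$\ell$ is odd, exceeds the Coxeter number, is prime to $|\Lambda/\Lambda_r|$, and is prime to $3$ in type $G_2$.}
\end{equation}
Let $U$ be Lusztig's quantum group at $q$ and $u\subset U$ the small quantum group. Let $\cR$ be the ribbon category of finite-dimensional $U$-modules of type $1$ with weights in $\Lambda_r$. We refer to \cite{APW,And} for linkage, translation functors and tilting modules. The linkage classes are the dot orbits of $W_\ell=W\ltimes\ell\Lambda_r$.

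For a $G$-module $V$, write $V^{[1]}$ for its pullback under the quantum Frobenius map. It is \emph{transparent}, meaning that its double braiding with every object of $\cR$ is the identity. The braiding of two such pullbacks is the flip.

Let $\cT\subset\cR$ be the category of tilting modules, and $T(\lambda)$ the indecomposable one of highest weight $\lambda$. Put $\cK=K^b(\cT)$. The natural functor $\cK\to D^b(\cR)$ is a monoidal equivalence, and we identify the two categories. Every object of $\cK$ is isomorphic to a \emph{minimal} complex, one whose differentials lie in the radical of $\cT$.

\subsection{Cohomology and Supports}
By \cite{GK}, the algebra $A=\HH^\bullet(u,\C)$ is $\C[\cN]$, with linear functions in degree $2$. For $X,Y\in\cK$, the space $\Ext^\bullet_u(X,Y)$ is a finitely generated graded $G$-equivariant $A$-module with invariants $\Hom^\bullet_{\cK}(X,Y)$. Composition and tensor product of classes are $G$-equivariant and $A$-bilinear. Also
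\begin{equation}\label{E:twist}
\Ext^\bullet_u(X\otimes V_1^{[1]},Y\otimes V_2^{[1]})=\Ext^\bullet_u(X,Y)\otimes\Hom_\C(V_1,V_2).
\end{equation}

The \emph{support} $\VV(X)\subseteq\cN$ is the support of the $A$-module $\Ext_u^\bullet(X,X)$. It is closed and $G$-stable, and it contains the supports of $\Ext^\bullet_u(X,Y)$ and $\Ext^\bullet_u(Y,X)$ for every $Y$. Moreover $\VV(X^*)=\VV(X)$ and $\VV(X\otimes Y)\subseteq\VV(X)\cap\VV(Y)$.

Let $\widetilde\cN\to\cN$ be the Springer resolution, and let $\langle1\rangle$ denote the shift of the grading by $\C^\times$. We need the following part of the main theorem of \cite{ABG}; see also \cite{Bez1}.

\begin{theorem}\label{T:ABG}
There is a triangulated functor $\Phi\colon D^b\operatorname{Coh}^{G\times\C^\times}(\widetilde\cN)\to\cK$ with $\Phi(V\otimes\cO\langle j\rangle)\cong V^{[1]}[j]$ for $G$-modules $V$ and integers $j$. On morphisms between these objects it is given by the identification $\C[\widetilde\cN]=A$ and \eqref{E:twist}.
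\end{theorem}

The supports of tilting modules are described by the next theorem. Part (1) combines \cite{Ost,Bez1,Bez2,Lus}, and part (2) is from \cite{Bez1}.

\begin{theorem}\label{T:Bez}
Let $T\in\cT$ be indecomposable.
\begin{enumerate}
\item The set $\VV(T)$ is the closure of a nilpotent orbit $O_T$. An indecomposable $T'$ with $\VV(T')\subseteq\VV(T)$ is a summand of $T\otimes M$ for some $M\in\cT$. Each distinguished orbit equals $O_T$ for only finitely many $T$.
\item We have $\HH^\bullet(u,T)\ne0$ if and only if $T=T(w\cdot0)$ with $w\in W_\ell$ minimal in $WwW$. In that case $\HH^\bullet(u,T)$ is the total cohomology of a simple perverse coherent sheaf with support $\overline{O_T}$. In particular, on the complement of $\overline{O_T}\setminus O_T$ it is the direct image of an irreducible $G$-equivariant vector bundle $\mathcal L_T$ on $O_T$. Every pair of an orbit and an irreducible equivariant bundle on it equals $(O_T,\mathcal L_T)$ for exactly one such $T$.
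\end{enumerate}
\end{theorem}

\subsection{Slodowy Slices}\label{SS:slices}
In this subsection $e$ is an arbitrary nilpotent element. Define $O$, $(e,h,f)$, $Q$ and $S$ as in the introduction, and put $B=\C[S]$. Let $\gamma\colon\C^\times\to G$ be the cocharacter with derivative $h$. We use the following facts from \cite{Slo,GG}.

The map $G\times S\to\cN$ is smooth, and $S$ meets $\overline O$ transversally in the single point $e$. The action $t\cdot x=t^2\gamma(t^{-1})x$ commutes with $Q$ and contracts $S$ to $e$. It gives $B$ the \emph{Kazhdan grading}, in which $B^0=\C$, $B^1=0$, and $B^d=0$ for $d<0$. Thus a closed $G$-stable subset of $\cN$ meets $S$ if and only if it contains $e$. Taking the fiber at $e$ identifies irreducible equivariant bundles on $O$ with irreducible $Q$-modules.

In a graded equivariant $A$-module, give an element of degree $i$ and $h$-weight $j$ the Kazhdan degree $i+j$. With this grading the surjection $A\to B$ preserves degrees. Define
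\[
\cE^\bullet(X,Y)=\Ext^\bullet_u(X,Y)\otimes_AB,\qquad \EE^\bullet(X,Y)=\cE^\bullet(X,Y)^Q,
\]
both with the Kazhdan grading. The first is a finitely generated $B$-module, so it is bounded below. Both inherit composition, tensor products and duality isomorphisms from $\Ext_u$. There is a degree-preserving map $\Hom^\bullet_\cK(X,Y)\to\EE^\bullet(X,Y)$ compatible with these operations. The image of $\id_X$ is nonzero if and only if $e\in\VV(X)$.

\begin{lemma}\label{L:exact}
The functor $-\otimes_AB$ is exact on $G$-equivariant $A$-modules. Hence $\cE^\bullet$ and $\EE^\bullet$ take triangles in either variable to long exact sequences.
\end{lemma}

\begin{proof}
The pullback of an equivariant module $\mathcal M$ along the flat map $G\times S\to\cN$ is $\C[G]\otimes(\mathcal M\otimes_AB)$. This proves exactness. Connecting maps are equivariant, so they raise Kazhdan degrees by one. Taking invariants is exact because $Q$ is reductive.
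\end{proof}

Put $\atyp(X)=\dim(\VV(X)\cap S)$, with $\dim\emptyset=0$. Call $X$ \emph{typical} if $\atyp(X)=0$, or equivalently if $\VV(X)\cap S\subseteq\{e\}$. Let
\[
\cI=\{T\in\cT\mid e\notin\VV(T)\},\qquad \cJ=\{T\in\cT\mid T\text{ is typical}\}.
\]
These are thick tensor ideals. An indecomposable $T$ lies in $\cJ\setminus\cI$ exactly when $O_T=O$.

\subsection{The Tensor Category}\label{SS:category}
Now let $e$ be distinguished. Then $Q$ is finite and all $h$-weights of $G$-modules are even. In particular, Kazhdan degrees have the same parity as cohomological degrees.

By Theorem \ref{T:Bez}(1), every thick tensor ideal strictly containing $\cI$ contains $\cJ$, and $\cJ\setminus\cI$ has finitely many indecomposables. Hence \cite[Theorem 2.4.1]{CEO} applies, together with the construction of \cite[Section 2]{BEO}; both are recalled in \cite[Section 1]{New}. They give the following.

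\begin{theorem}\label{T:CEO}
Let $\cI^{\max}$ be the largest tensor ideal of morphisms in $\cT$ which contains $\id_T$ precisely for $T\in\cI$. Then $\cT/\cI^{\max}$ has an abelian envelope $\cC$, which is a finite braided tensor category. The braided monoidal functor $F\colon\cT\to\cC$ has kernel $\cI^{\max}$. The projective objects of $\cC$ are the $FP$ with $P\in\cJ$. The map $\Hom_U(P,T)\to\Hom_\cC(FP,FT)$ is onto for $P\in\cJ$ and $T\in\cT$.
\end{theorem}

Projective and injective objects of $\cC$ coincide, as in every finite tensor category \cite{EGNO}. Since $F$ is full on $\cJ$, it takes radical morphisms in $\cJ$ to radical morphisms. It also gives a bijection from the indecomposables of $\cJ\setminus\cI$ to the indecomposable injectives.

Applying $F$ termwise gives a monoidal triangulated functor $F\colon\cK\to D^b(\cC)$. We write
\[
\DD^d(X,Y)=\Hom_{D^b(\cC)}(FX,FY[d]),
\]
and we let $D^{\ge m}$ denote the objects of $D^b(\cC)$ with no cohomology in degrees below $m$.

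\section{Projective Resolutions}\label{S:res}

\subsection{Typical Objects}\label{SS:typical}
The two lemmas of this subsection hold for every nilpotent $e$. This generality is needed, since the proof of the second uses the first at other orbits.

\begin{lemma}\label{L:tilting}
\leavevmode
\begin{enumerate}
\item For each irreducible $Q$-module $\pi$ there is a unique indecomposable $P_\pi\in\cJ$ with $\cE^\bullet(\one,P_\pi)\cong\pi$. For all other indecomposables $P\in\cJ$ we have $\cE^\bullet(\one,P)=0$.
\item If $P\in\cJ$ and $T\in\cT$, then $\EE^d(P,T)=0$ for $d\neq0$, and $\Hom_U(P,T)\to\EE^0(P,T)$ is onto. The same holds with $P$ and $T$ interchanged.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P\in\cJ$ be indecomposable. If $\cE^\bullet(\one,P)\ne0$, then $O_P=O$ and $\HH^\bullet(u,P)\neq0$. Conversely, suppose these two conditions hold. The slice $S$ avoids $\overline O\setminus O$ and meets $O$ transversally at $e$. So by Theorem \ref{T:Bez}(2), $\cE^\bullet(\one,P)$ is the fiber of $\mathcal L_P$ at $e$. The bijection in that theorem now gives (1).

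Write $P_0$ for the module belonging to the trivial representation. By (1), the space $\EE^\bullet(\one,P_0)$ is one-dimensional, and $\EE^\bullet(\one,P)=0$ for every other indecomposable $P\in\cJ$. Since $e\in\VV(P_0)$, the coevaluation $\one\to P_0\otimes P_0^*$ has nonzero image in $\EE^0$. Decompose $P_0\otimes P_0^*\in\cJ$ into indecomposables. Some component of the coevaluation has nonzero image, and its target must be $P_0$. Hence $\EE^\bullet(\one,P_0)$ lies in degree $0$ and is spanned by a $U$-homomorphism.

This proves (2) for $\EE^\bullet(\one,P)$ with $P\in\cJ$. The general case follows by duality, because $T\otimes P^*$ and $P\otimes T^*$ lie in $\cJ$.
\end{proof}

Related statements about minimal tilting complexes and tensor ideals appear in \cite{Gru,BKN}. We give a direct proof of the one we need.

\begin{lemma}\label{L:minimal}
If $X\in\cK$ is a minimal complex, then $\VV(X^i)\subseteq\VV(X)$ for all $i$. In particular, a typical object is isomorphic to a complex with terms in $\cJ$.
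\end{lemma}

\begin{proof}
Let $O'$ be maximal among the orbits contained in $\bigcup_i\VV(X^i)$. It suffices to prove $O'\subseteq\VV(X)$. Choose $e'\in O'$, and form $\EE$ and $\cJ$ with respect to $e'$. By maximality every $X^i$ lies in $\cJ$.

Let $b$ be the largest index with $e'\in\VV(X^b)$. Choose an indecomposable summand $T$ of $X^b$ with $e'\in\VV(T)$, with inclusion $\alpha$ and projection $\beta$. By Lemmas \ref{L:exact} and \ref{L:tilting}(2), $\EE^\bullet(T,X)$ is the cohomology of the complex with terms $\EE^0(T,X^i)$. The term with $i=b+1$ vanishes, so $\alpha$ is a cocycle.

Suppose $\alpha$ is a coboundary. By Lemma \ref{L:tilting}(2) there is $\varphi\in\Hom_U(T,X^{b-1})$ with $\alpha=\partial\varphi$ in $\EE^0(T,X^b)$, where $\partial$ is the differential of $X$. Then $\id_T=\beta\partial\varphi$ in $\EE^0(T,T)$. But $\beta\partial\varphi$ is nilpotent, as $\partial$ is radical. So $\id_T=0$ in $\EE^0(T,T)$, contrary to $e'\in\VV(T)$. Therefore $\EE^b(T,X)\neq0$, which forces $e'\in\VV(X)$.
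\end{proof}

From now on $e$ is distinguished.

\subsection{The Algorithm}\label{SS:algorithm}
A \emph{partial resolution of length $m$} of $X\in\cK$ is a triangle
\[
Z\to X\to R\to Z[1]
\]
in which $R$ is typical and $FZ\in D^{\ge m}$. By Lemma \ref{L:minimal}, $FR$ is then isomorphic to a bounded complex of projective-injective objects, and it has the same cohomology as $FX$ in degrees below $m-1$.

Fix $P\in\cJ\setminus\cI$ and consider the translation functor $\Theta=P\otimes P^*\otimes-$. Its values are typical. Coevaluation gives a natural map $\id\to\Theta$, as in the construction of an Adams resolution. Suppose that $FX\in D^{\ge a}$. We begin with $Z_0=X$ and $R_0=0$, a partial resolution of length $a$. Given a partial resolution $Z_m\to X\to R_m$ of length $a+m$, we lengthen it as follows.

\smallskip
\noindent\textbf{Step 1:} Translate the remainder, and set $Z_{m+1}=\cone(Z_m\to\Theta Z_m)[-1]$. Then $Z_{m+1}=C\otimes Z_m$, where $C$ is the complex $\one\to P\otimes P^*$ in degrees $0$ and $1$. Since $FP\ne0$, the map $\one\to FP\otimes FP^*$ is injective. So $FC\in D^{\ge1}$, and hence $FZ_{m+1}\in D^{\ge a+m+1}$.

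\smallskip
\noindent\textbf{Step 2:} Set $R_{m+1}=\cone(Z_{m+1}\to X)$. The octahedral axiom gives a triangle $\Theta Z_m\to R_{m+1}\to R_m$, so $R_{m+1}$ is typical.

\smallskip
The result for $X$ is obtained from the result for $\one$ by tensoring with $X$. We record this, reserving the letter $R_m$ for the case $X=\one$.

\begin{theorem}\label{T:algorithm}
There are typical objects $R_m$ and morphisms $g_m\colon\one\to R_m$ such that $g_m$ factors through $g_{m+1}$, and such that
\[
C^{\otimes m}\otimes X\to X\xrightarrow{\ g_m\otimes X\ }R_m\otimes X
\]
is a partial resolution of length $a+m$ whenever $FX\in D^{\ge a}$.
\end{theorem}

\subsection{Key Properties}
The remainders in Theorem \ref{T:algorithm} vanish in low degrees after applying $F$. We must show that they also vanish in low degrees on the slice. The next lemma reduces this to typical objects.

\begin{lemma}\label{L:Koszul}
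There are a typical object $K\in\cK$ and an integer $\sigma$ with the following properties.
\begin{enumerate}
\item $K$ is an iterated extension of shifts of modules $V^{[1]}$.
\item If $\cE^\bullet(\one,X)$ is nonzero and $d_0$ is its lowest degree, then $\cE^{d_0+\sigma}(\one,K\otimes X)\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\fa\subseteq A^{2n}$ consist of the functions vanishing on $\overline O$, where $n\geq 1$ is so large that the zero set of $\fa$ is $\overline O$. Let $K$ be the image under $\Phi$ of the Koszul complex of $\fa$ on $\widetilde\cN$. By Theorem \ref{T:ABG}, the stupid filtration expresses $K$ as an iterated extension of the objects $(\bigwedge^i\fa)^{[1]}[i-2ni]$, and consecutive pieces are linked by the Koszul differentials. This gives (1).

For each $X$ we obtain a spectral sequence of equivariant $A$-modules with finitely many columns,
\[
E^1_i={\textstyle\bigwedge^i}\fa\otimes\HH^\bullet(u,X)\ \Longrightarrow\ \HH^\bullet(u,K\otimes X).
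\]
Here $x_1\wedge\dots\wedge x_i\otimes y$ has total degree $\sum_k(\deg x_k-1)+\deg y$. The differential $d^s$ lowers $i$ by $s$ and raises the total degree by one, and $d^1$ is the Koszul differential. Thus $\fa$ annihilates $E^2$. Taking $X=K^*$ gives $\VV(K)\subseteq\overline O$, so $K$ is typical.

Now apply the exact functor $-\otimes_AB$ and use Kazhdan degrees. The first page becomes $\bigwedge^i\fa\otimes\cE^\bullet(\one,X)$, and the same formula gives total degrees. Write $\fa=\fa_-\oplus\fa_+$, where $\fa_-$ has degrees at most $0$ and $\fa_+$ has degrees at least $1$. Elements of $\fa_-$ vanish at $e$ and $B$ is positively graded, so $\fa_-$ maps to zero in $B$.

Let $x_1,\dots,x_b$ be a homogeneous basis of $\fa_-$, and put $\sigma=\sum_k(\deg x_k-1)$. A factor from $\fa_-$ contributes at most $-1$ to the total degree, and a factor from $\fa_+$ contributes at least $0$. It follows that
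\begin{itemize}
\item the whole first page lies in total degrees at least $d_0+\sigma$;
\item for $s\geq1$, the column $i=b-s$ lies in total degrees at least $d_0+\sigma+s$, because each of its monomials omits at least $s$ of the $x_k$.
\end{itemize}
Take $0\ne y\in\cE^{d_0}(\one,X)$. The element $x_1\wedge\dots\wedge x_b\otimes y$ has total degree $d_0+\sigma$. It is killed by $d^1$ because $\fa_-$ acts by zero. It is killed by $d^s$ for $s\ge2$ by the second observation, and it is never a boundary by the first. So it survives, which proves (2).
\end{proof}

\begin{theorem}\label{T:estimate}
There is a constant $c$ such that, for all $X\in\cK$ and all integers $m$,
\[
FX\in D^{\ge m}\quad\Longrightarrow\quad\cE^d(\one,X)=0\ \text{ for } d<m-c .
\]
\end{theorem}

\begin{proof}
Choose $a$ with $FK\in D^{\ge a}$. Since $Q$ is finite, Lemma \ref{L:tilting}(1) provides $c_0$ such that $\cE^d(\one,P)=0$ for all $P\in\cJ$ and $d<-c_0$.

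Let $FX\in D^{\ge m}$, and let $Y$ be a minimal complex isomorphic to $K\otimes X$. Its terms lie in $\cJ$ by Lemma \ref{L:minimal}. So $FY$ is a bounded complex of injectives with radical differentials. The differential leaving its lowest nonzero term cannot be a monomorphism, since it would split. Thus that term contributes to cohomology.

As $FY\in D^{\ge m+a}$, we conclude that $FY^i=0$ for $i<m+a$. For such $i$ we have $Y^i\in\cI$, and so $\cE^\bullet(\one,Y^i)=0$. The stupid filtration of $Y$ now gives $\cE^d(\one,Y)=0$ for $d<m+a-c_0$. By Lemma \ref{L:Koszul}(2), the constant $c=c_0+\sigma-a$ works.
\end{proof}

\begin{cor}\label{C:converge}
Fix $X$ and $d$. For all sufficiently large $m$, the morphism $g_m\otimes X$ induces bijections on $\EE^d(\one,-)$ and on $\DD^d(\one,-)$. The same is true of $X\otimes g_m$.
\end{cor}

\begin{proof}
By Theorems \ref{T:algorithm} and \ref{T:estimate}, both theories vanish on $C^{\otimes m}\otimes X$ in degrees $d$ and $d+1$ once $m$ is large. The last assertion follows using the braiding.
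\end{proof}

\section{Cohomology}\label{S:cohomology}

\subsection{Comparison on Typical Objects}
Abbreviate $\EE^\bullet(X)=\EE^\bullet(\one,X)$ and $\DD^\bullet(X)=\DD^\bullet(\one,X)$. Each theory receives a map from $\Hom^\bullet_\cK(\one,X)$. Each has an external product $(x,y)\mapsto xy$, taking classes on $X$ and $Y$ to a class on $X\otimes Y$.

\begin{lemma}\label{L:typicalcomparison}
For typical $R$ there is a natural isomorphism $\psi\colon\EE^\bullet(R)\to\DD^\bullet(R)$. It commutes with shifts, with external products, and with the maps from $\Hom_\cK^\bullet(\one,R)$.
\end{lemma}

\begin{proof}
First let $P\in\cJ$. Both $\EE^\bullet(P)$ and $\DD^\bullet(P)$ lie in degree zero and are quotients of $\Hom_U(\one,P)$. For $\EE$ this is Lemma \ref{L:tilting}. For $\DD$ it follows from Theorem \ref{T:CEO}, duality, and the injectivity of $FP$.

The morphisms of $\cT$ that vanish in $\EE^0$ form a tensor ideal which contains $\id_T$ precisely for $T\in\cI$. This ideal is contained in $\cI^{\max}$, so we obtain a surjection $\EE^0(P)\to\DD^0(P)$. Among indecomposables $P\in\cJ$, the source is nonzero only for $P_0$, where it has dimension one. The target is nonzero when $FP$ is the injective hull of $\one$. So the surjection is bijective for every $P\in\cJ$. Denote the common quotient by $\Gamma(P)$.

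By Lemma \ref{L:minimal} we may assume that $R$ has terms in $\cJ$. The stupid filtration identifies both $\EE^d(R)$ and $\DD^d(R)$ with the $d$th cohomology of the complex $\Gamma(R^\bullet)$. Explicitly, a class of degree $d$ lifts to the subcomplex $R^{\ge d}$, and the image of the lift under $R^{\ge d}\to R^d[-d]$ is a representing cocycle. This defines $\psi$. It is natural for chain maps and commutes with shifts. A chain map $\one\to R[d]$ is represented in both theories by its component in $\Gamma(R^d)$.

It remains to consider products. For two such complexes $R$ and $R'$, the complex $R^{\ge d}\otimes (R')^{\ge d'}$ is a subcomplex of $(R\otimes R')^{\ge d+d'}$. Hence, in either theory, a product of classes is represented by the product of representing cocycles, taken on $R^d[-d]\otimes (R')^{d'}[-d']$. These cocycles are images of morphisms in $\cK$, and in both theories their product is the image of the tensor product of those morphisms.
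\end{proof}

\subsection{The Comparison Theorem}

\begin{theorem}\label{T:comparison}
For $X,Y\in\cK$ there are natural graded isomorphisms
\[
\psi\colon\Big(\Ext^\bullet_u(X,Y)\otimes_{\C[\cN]}\C[S]\Big)^Q\xrightarrow{\ \sim\ }\Hom^\bullet_{D^b(\cC)}(FX,FY).
\]
They respect composition, tensor products, and the maps from $\Hom^\bullet_\cK(X,Y)$. In particular, $\Ext_\cC^\bullet(\one,\one)\cong\C[S]^Q$ as graded algebras.
\end{theorem}

\begin{proof}
We first define $\psi\colon\EE^d(X)\to\DD^d(X)$. For large $m$, Corollary \ref{C:converge} and Lemma \ref{L:typicalcomparison} give isomorphisms
\[
\EE^d(X)\xrightarrow{\ \sim\ }\EE^d(R_m\otimes X)\xrightarrow{\ \psi\ }\DD^d(R_m\otimes X)\xleftarrow{\ \sim\ }\DD^d(X).
\]
The composite does not depend on $m$, because $g_m$ factors through $g_{m+1}$ and $\psi$ is natural on typical objects. It is natural in $X$ and agrees with the earlier $\psi$ when $X$ is typical. It also commutes with shifts and with the maps from $\Hom^\bullet_\cK(\one,X)$.

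Let $x\in\EE^d(X)$ and $y\in\EE^{d'}(Y)$. Put $\alpha=g_m\otimes X$ and $\beta=Y\otimes g_{m'}$. Applying Corollary \ref{C:converge} twice, we may choose $m$ and then $m'$ so that $\alpha\otimes\beta$ induces a bijection on $\DD^{d+d'}$. The targets of $\alpha$ and $\beta$ are typical. So naturality and Lemma \ref{L:typicalcomparison} give
\[
(\alpha\otimes\beta)_*\psi(xy)=\psi(\alpha_*x\cdot\beta_*y)=\psi(\alpha_*x)\,\psi(\beta_*y)=(\alpha\otimes\beta)_*\big(\psi(x)\psi(y)\big).
\]
Therefore $\psi(xy)=\psi(x)\psi(y)$.

In general, define $\psi$ through the identifications $\EE^\bullet(X,Y)=\EE^\bullet(Y\otimes X^*)$ and $\DD^\bullet(X,Y)=\DD^\bullet(Y\otimes X^*)$. In both theories, composition is the external product followed by an evaluation morphism of $\cK$. Likewise, the tensor product of two classes is the external product followed by a morphism of $\cK$ built from the braiding. So $\psi$ respects both operations. Taking $X=Y=\one$ gives the last statement.
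\end{proof}

\subsection{The Symmetric Center}
The symmetric center $\cC'$ is the full subcategory of transparent objects of $\cC$. We first construct the objects that it will turn out to contain.

\begin{lemma}\label{L:iota}
There is a fully faithful braided tensor functor $\iota\colon\Rep Q\to\cC'$ with the following properties.
\begin{enumerate}
\item $\Ext^d_\cC(\iota\pi,\iota\pi')\cong(B^d\otimes\Hom_\C(\pi,\pi'))^Q$, compatibly with composition and tensor products.
\item If $\pi$ is irreducible, then $\iota\pi$ is simple with injective hull $FP_\pi$.
\item If $V$ is a $G$-module with $h$-weight spaces $V_j$, then $FV^{[1]}\cong\bigoplus_j\iota(V_j)[-j]$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\gamma(-1)=1$, and $\gamma(t)$ fixes $e$ only if $t^2=1$. So $H=Q\times\gamma(\C^\times)$ is a closed reductive subgroup of $G$. Every $H$-module is therefore a summand of the restriction of a $G$-module.

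For $G$-modules $V$ and $V'$, formula \eqref{E:twist} gives
\[
\EE^\bullet(V^{[1]},V'^{[1]})=(B\otimes\Hom_\C(V,V'))^Q .
\]
Its degree zero part contains $\Hom_H(V,V')$. By Theorem \ref{T:comparison}, the assignment $V\mapsto FV^{[1]}$ is thus a braided monoidal functor on the full subcategory of $\Rep H$ formed by restrictions of $G$-modules. Since $D^b(\cC)$ is idempotent complete, it extends to $\iota\colon\Rep H\to D^b(\cC)$. Passing to summands in \eqref{E:twist} yields
\begin{equation}\label{E:iota}
\Hom^\bullet_{D^b(\cC)}(FX\otimes\iota\pi,\,FY\otimes\iota\pi')\cong\big(\cE^\bullet(X,Y)\otimes\Hom_\C(\pi,\pi')\big)^Q,
\end{equation}
where $\pi$ and $\pi'$ are graded by $h$-weights.

Regard $Q$-modules as $H$-modules of weight $0$. If $\pi$ has weight $j$, the identity of $\pi$ gives mutually inverse classes of degrees $\pm j$ between $\iota\pi$ and $\iota(\pi|_Q)$. Hence $\iota\pi\cong\iota(\pi|_Q)[-j]$, which proves (3).

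Let $\pi$ be a nonzero $Q$-module. By \eqref{E:iota}, $\iota\pi\ne0$. In $D^b(\cC)$, the highest and the lowest degree of cohomology are each additive under tensor products of nonzero objects. All tensor powers of $\iota\pi$ are direct sums of objects from a fixed finite list, since $Q$ is finite. So both degrees are zero, and $\iota\pi\in\cC$. Now \eqref{E:iota} gives (1) and full faithfulness.

Being a summand of some $FV^{[1]}$, the object $\iota\pi$ has trivial double braiding with every $FT$, and so with every projective. Every object of $\cC$ is a quotient of a projective, so $\iota\pi\in\cC'$.

Finally, let $\pi$ be irreducible and let $P\in\cJ\setminus\cI$ be indecomposable. By \eqref{E:iota},
\[
\Hom_\cC(\iota\pi,FP)=\Hom_Q(\pi,\cE^0(\one,P)).
\]
By Lemma \ref{L:tilting}(1) this vanishes unless $P=P_\pi$, and then it has dimension at most one. The sum of these dimensions over all $P$ is the length of $\iota\pi$. This proves (2).
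\end{proof}

\begin{theorem}\label{T:center}
The functor $\iota\colon\Rep Q\to\cC'$ is an equivalence. The de-equivariantization $\overline\cC$ of $\cC$ by $Q$ is a nondegenerate braided finite tensor category, and $\Ext^\bullet_{\overline\cC}(\one,\one)\cong\C[S]$.
\end{theorem}

\begin{proof}
For $N\in\cT$, take the partial trace over $N$ of the double braiding with $N$. This defines a natural endomorphism $z_N$ of the identity functor of $\cR$. Using $FN$ we obtain one on $\cC$, and $F$ intertwines the two. If $L\in\cC$ is transparent, then $z_N$ acts on $Y\otimes L$ as $z_N\otimes\id_L$.

On a module of highest weight $\lambda$, the operator $z_N$ acts by $\sum_\nu\dim N_\nu\,q^{2(\nu,\lambda+\rho)}$. The characters of tilting modules span the $W$-invariant functions on the maximal torus of $G$. So these scalars, as $N$ varies, determine exactly the set $W\cdot\lambda+\ell\Lambda$. Note also that $\ell\Lambda\cap\Lambda_r=\ell\Lambda_r$ by \eqref{E:ell}.

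Let $L\in\cC'$ be simple, with injective hull $FP$, where $P=T(\lambda)$ and $O_P=O$. Each $z_N$ acts on $L$ by the same scalar as on $\one$. Hence $\lambda=w\cdot0$, where $w\in W_\ell$ is minimal in $Ww$. We claim that $w$ is minimal in $WwW$.

Suppose not, so that $ws<w$ for a simple reflection $s\in W$. For this argument we allow modules with weights in $\Lambda$. Put $\mu=-\omega_s$, the negative of the fundamental weight belonging to $s$. It lies on the $s$-wall of the fundamental alcove and on no other wall. Let $\nu$ be the dominant weight in $W\mu$, and put $M=T(\nu)$.

Translation onto this wall is a summand of $M\otimes-$, and translation out of it is a summand of $M^*\otimes-$. Since $ws<w$, the weight $w\cdot\mu$ is dominant and $P$ is a summand of $M^*\otimes T(w\cdot\mu)$. Since $\mu$ is not dominant, translation onto the wall kills $\one$. This says that $\nu\notin W_\ell\cdot\mu$. As $\nu-\mu\in\Lambda_r$, the sets $W\cdot\nu+\ell\Lambda$ and $W\cdot\mu+\ell\Lambda$ are disjoint.

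Choose a simple module $V$ for the simply connected cover of $G$ such that
\[
X_1=M\otimes V^{[1]}\qquad\text{and}\qquad X_2=T(w\cdot\mu)\otimes V^{[1]}
\]
have weights in $\Lambda_r$. This is possible because $\ell$ is prime to $|\Lambda/\Lambda_r|$. By the Steinberg tensor product theorem, the highest weights of the composition factors of $X_1$ lie in $W\cdot\nu+\ell\Lambda$, and those of $X_2$ lie in $W\cdot\mu+\ell\Lambda$. So some $z_N$ has a single eigenvalue on each of $X_1$ and $X_2$, and the two eigenvalues differ.

As $L$ is transparent, it follows that $\Hom_{D^b(\cC)}(FX_1\otimes L,FX_2)=0$. But $P$ is a summand of $X_1^*\otimes X_2$, so this space contains $\Hom_\cC(L,FP)\ne0$. This contradiction proves the claim.

By Theorem \ref{T:Bez}(2) we now have $P=P_\pi$ for some $\pi$, so $L\cong\iota\pi$ by Lemma \ref{L:iota}(2). There are no nonsplit extensions between the objects $\iota\pi$, because $B^1=0$. Hence $\iota$ is an equivalence onto $\cC'$.

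The category $\overline\cC$ consists of modules in $\cC$ over the algebra $\iota(\C[Q])$ of functions on $Q$; see \cite[Section 8.23]{EGNO}. Testing against free modules shows that a transparent object of $\overline\cC$ is transparent in $\cC$. It is therefore a $\C[Q]$-module in $\Rep Q$, and so a multiple of the unit. Finally, adjunction and Lemma \ref{L:iota}(1) give isomorphisms of algebras
\[
\Ext^\bullet_{\overline\cC}(\one,\one)\cong\Ext^\bullet_\cC(\one,\iota(\C[Q]))\cong(B\otimes\C[Q])^Q\cong B.\qedhere
\]
\end{proof}

\subsection{Hilbert--Poincar\'e Series}
Let $d_1,\dots,d_r$ be the degrees of the basic invariants of $\fg$, and let $\fg^e_j$ be the $h$-weight spaces of the centralizer of $e$.

\begin{cor}\label{C:series}
Let $\pi$ be an irreducible $Q$-module. Let $s_d(\pi)$ be the multiplicity of the projective cover of $\iota\pi$ in the $d$th term of the minimal projective resolution of $\one$. Then
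\[
\sum_{d\ge0}s_d(\pi)t^d=\frac{\prod_{i=1}^r(1-t^{2d_i})}{|Q|}\sum_{g\in Q}\frac{\operatorname{tr}(g,\pi)}{\prod_{j\ge0}\det\big(1-t^{j+2}g\mid\fg^e_j\big)} .
\]
\end{cor}

\begin{proof}
Lemma \ref{L:iota} gives $s_d(\pi)=\dim(B^d\otimes\pi)^Q$. The coordinate ring of $e+\fg^f$ is the symmetric algebra of $\fg^e$, with $\fg^e_j$ in degree $j+2$. The basic invariants form a regular sequence in it which cuts out $S$ \cite{Slo}. Now apply Molien's formula.
\end{proof}

\begin{example}
Let $e$ be subregular in type $G_2$. Then $S$ is the Kleinian singularity $D_4$, the group $Q$ is the symmetric group on three letters, and $S/Q$ is the singularity $E_7$. The cohomology ring of $\cC$ has generators in degrees $8$, $12$ and $18$, with one relation in degree $36$.
\end{example}

\section{Support Varieties and Complexity}\label{S:support}

\subsection{Finiteness}
Identify $\Ext^\bullet_\cC(\one,\one)$ with $B^Q$. Before using support varieties we need a finiteness statement for all objects of $\cC$, including those not known to lie in the image of $F$. Its proof is a variant of the tensor nilpotence argument of Hopkins and Neeman \cite{Nee}. A complex is \emph{perfect} if it is isomorphic to a bounded complex of projectives.

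\begin{lemma}\label{L:fg}
For every $L\in\cC$, the $B^Q$-module $\Ext^\bullet_\cC(\one,L)$ is finitely generated.
\end{lemma}

\begin{proof}
Let $\cD\subseteq D^b(\cC)$ consist of the complexes with cohomology in $\cC'$. By Theorem \ref{T:center} and the vanishing of $B^1$, it is a triangulated subcategory closed under truncations, tensor products and duals. Graded morphism spaces in $\cD$ are finitely generated over $B^Q$ by Lemma \ref{L:iota}(1).

Choose homogeneous generators $\zeta_1,\dots,\zeta_k$ of $B^Q$ of positive degree, and put $M=\bigotimes_i\cone(\zeta_i)\in\cD$. A power of each $\zeta_i$ annihilates $\Hom^\bullet(\iota\pi\otimes M,M)$, so this space is finite-dimensional. Since there are finitely many irreducible $\pi$, there is $n\ge1$ such that
\begin{equation}\label{E:bounded}
\Hom(Y\otimes M,M)=0\qquad\text{for all }Y\in\cD\cap D^{\ge n}.
\end{equation}

The object $FK$ is perfect by Lemma \ref{L:minimal}. It lies in $\cD$ by Lemmas \ref{L:Koszul}(1) and \ref{L:iota}(3). It is nonzero by Lemma \ref{L:Koszul}(2) and Theorem \ref{T:estimate}. Complete its coevaluation to a triangle
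\[
Y\xrightarrow{\ \eta\ }\one\to FK\otimes FK^*\to Y[1].
\]
The coevaluation is injective on zeroth cohomology, so $\eta$ is zero there. Hence $\eta$ factors through the truncation $\tau^{\ge1}Y$, and $\eta^{\otimes n}$ factors through $(\tau^{\ge1}Y)^{\otimes n}\in\cD\cap D^{\ge n}$. By \eqref{E:bounded}, $\eta^{\otimes n}\otimes M=0$. Thus $M$ is a summand of $\cone(\eta^{\otimes n})\otimes M$. That complex is perfect because $\cone(\eta)$ is, so $M$ is perfect.

It follows that $\Hom^\bullet(\one,M\otimes L)$ is finite-dimensional. We now remove the factors of $M$ one at a time. For $Z\in D^b(\cC)$, the module $\mathcal M=\Hom^\bullet(\one,Z)$ is bounded below, and $\mathcal M/\zeta_i\mathcal M$ embeds, up to a shift, in $\Hom^\bullet(\one,\cone(\zeta_i)\otimes Z)$. If the latter is finitely generated, then so is $\mathcal M$ by the graded Nakayama lemma. After $k$ steps we reach $Z=L$.
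\end{proof}

\subsection{Complexity and Support Varieties}
For $Y\in D^b(\cC)$, let $\VV_\cC(Y)\subseteq S/Q$ be the support of the $B^Q$-module $\Hom^\bullet(Y,Y)$. For $Y\in\cC$, the \emph{complexity} $c_\cC(Y)$ is the least integer $c\ge0$ such that the $d$th term of its minimal projective resolution has length $O(d^{c-1})$. By Lemma \ref{L:fg} and \cite[Theorem 4.1]{BPW}, we have $c_\cC(Y)=\dim\VV_\cC(Y)$.

\begin{theorem}\label{T:complexity}
For every $X\in\cK$,
\[
\VV_\cC(FX)=(\VV(X)\cap S)/Q .
\]
If $T\in\cT$ is indecomposable and $FT\ne0$, then
\[
c_\cC(FT)=\atyp(T)=\dim O_T-\dim O .
\]
In particular, $c_\cC(\one)=\dim\cN-\dim O$.
\end{theorem}

\begin{proof}
By Theorem \ref{T:comparison}, the annihilator of $\Hom^\bullet(FX,FX)$ is the kernel of $B^Q\to\EE^\bullet(X,X)$. This is the intersection of $B^Q$ with the kernel of $B\to\cE^\bullet(X,X)$. The latter ideal has zero set $\VV(X)\cap S$. Since $S\to S/Q$ is finite, the first formula follows.

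If $FT\neq0$, then $e\in\overline{O_T}$. The smoothness of $G\times S\to\cN$ gives $\dim(\overline{O_T}\cap S)=\dim O_T-\dim O$. Passing to the quotient by $Q$ does not change this dimension. For $T=\one$ the orbit $O_T$ is the regular one.
\end{proof}

\end{document}
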